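# Localization of multiple Fourier series at the critical index: beyond $L\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Riemann's localization principle for Bochner–Riesz means of the critical order $(n-1)/2$ on the torus $\mathbb T^n$, $n\ge2$. Bochner (1936) showed that it fails in $L^1$, and Stein (1958) proved it in $L\log L$. We show that Stein's condition is not optimal: localization holds, uniformly on compact sets, in $L(\log L)^{2/3}$. The same is true when the ball is replaced by any symmetric convex body whose boundary is real-analytic and positively curved. For $C^\infty$ bodies of this kind we find the exact condition: $L\log L$ always suffices, and every Orlicz class of order $o(t\log t)$ fails for a generic body. For analytic bodies localization fails in every class of order $o(t\log\log t)$, and the exact class remains undetermined. The proofs combine Poisson summation, Vinogradov's mean value theorem, and a majorant argument which makes the $L^p$ estimates independent of the radius.

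## 1. Introduction

Riemann's localization principle says that the convergence of the Fourier series of $f\in L^1(\mathbb T)$ at a point depends only on the values of $f$ near that point. In dimension $n\ge2$ the corresponding question concerns the Bochner–Riesz means
$$\sum_{k\in\mathbb Z^n,\ |k|<R}\Big(1-\frac{|k|^2}{R^2}\Big)^{\delta}\widehat f(k)\,e^{2\pi ik\cdot x}.\tag{1.1}$$
We say that *localization holds* in a class of functions if, whenever a member of the class vanishes near a point, its means at that point tend to $0$ as $R\to\infty$. For $\delta>(n-1)/2$ localization holds in $L^1$, and for $\delta<(n-1)/2$ it fails even for continuous functions; see [1, 2].

At the critical index $\delta=(n-1)/2$ the answer depends on the size of $f$. In 1936, Bochner [2] proved that localization holds in $L^1$ for Fourier integrals but fails in $L^1$ for Fourier series; see also [14, Ch. VII]. In 1958, Stein [11] proved that it holds for series in $L\log L$. Behind this result lies a comparison of the kernel $D_R$ of (1.1) with its Euclidean counterpart $H_R$. Stein's estimates [11, 12] are
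$$\|D_R-H_R\|_{L^p([-1/2,1/2]^n)}\le C\min\{p,\log R\},\qquad 2\le p\le\infty,\quad R\ge10.\tag{1.2}$$
Means of critical order have also been studied with other convex bodies in place of the ball. Liflyand [8] treated their Lebesgue constants, and Kim and Seeger [5] their strong summability. To our knowledge, however, neither (1.2) nor the condition $L\log L$ for localization has been improved.

In this paper we decide whether $L\log L$ is the true threshold. For the ball it is not. It is the threshold for the family of all smooth positively curved bodies, so an improvement for the ball cannot come from smoothness and curvature alone.

### 1.1 Notation

From now on $n\ge2$ and $\delta:=(n-1)/2$. We put $e(t):=e^{2\pi it}$ and identify $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ with $Q:=[-1/2,1/2]^n$. The standard basis is $\mathbf e_1,\dots,\mathbf e_n$, and we write $y=(y_1,y')\in\mathbb R\times\mathbb R^{n-1}$. The class $L(\log L)^\beta$ consists of the functions with $\int_{\mathbb T^n}|f|\log^\beta(2+|f|)<\infty$.

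Positive constants $c,C$, and those implied by $O$ and $\lesssim$, may change from line to line. They may depend on $n$, on the convex body and on fixed cutoff functions, but never on $R$, $p$ or the scale $M$ used below.

### 1.2 Riesz means associated with convex bodies

Let $\mathcal B$ be the family of origin-symmetric convex bodies in $\mathbb R^n$ whose boundary is $C^\infty$ and has positive Gaussian curvature. For $B\in\mathcal B$, let $\rho$ be the norm with unit ball $B$, and let $h(x):=\max_{\xi\in B}x\cdot\xi$ be the support function. The function $h$ is even, homogeneous of degree one and smooth off the origin. Its Hessian at $x\ne0$ is positive semidefinite with kernel $\mathbb Rx$.

Restricting $h$ to the unit sphere identifies $\mathcal B$ with an open subset of the Fréchet space of even functions in $C^\infty(\mathbb S^{n-1})$. Thus $\mathcal B$ is a Baire space. We call $B\in\mathcal B$ *analytic* if $\partial B$ is real-analytic. In that case the inverse of the Gauss map is analytic, so $h$ is real-analytic on $\mathbb R^n\setminus\{0\}$.

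Put $b(\xi):=(1-\rho(\xi)^2)_+^\delta$ and
$$D_R(x):=\sum_{k\in\mathbb Z^n}b(k/R)e(k\cdot x),\qquad H_R(x):=\int_{\mathbb R^n}b(\xi/R)e(\xi\cdot x)\,d\xi,\qquad S_Rf:=f*D_R.$$
The Euclidean ball is analytic and gives (1.1). Ellipsoids are also analytic, and they give the critical Riesz means of the Laplacian on arbitrary flat tori.

### 1.3 Main results

**Theorem 1.1.** *Let $B$ be analytic, $f\in L(\log L)^{2/3}$ and $0<r\le1/2$. Then*
$$\lim_{R\to\infty}\ \sup_{x\in\mathbb T^n}\Big|S_Rf(x)-\int_{|y|<r}f(x-y)H_R(y)\,dy\Big|=0.\tag{1.3}$$
*In particular, if $f$ vanishes on an open set, then $S_Rf\to0$ uniformly on its compact subsets.*

This follows from an improved kernel estimate.

**Theorem 1.2.** *Let $B$ be analytic. For $2\le p\le\infty$ and $R\ge10$,*
$$\|D_R-H_R\|_{L^p(Q)}\lesssim\big(\min\{p,\log R\}\big)^{2/3}.$$

**Remark 1.3.** For the ball, Theorem 1.2 lowers the exponent in both of Stein's bounds (1.2) from $1$ to $2/3$, in every dimension $n\ge2$. For an arbitrary $f\in L^1$, the supremum in (1.3) is $o((\log R)^{2/3})$. To see this, split $f$ into a bounded function and a function of small $L^1$ norm, and apply Theorem 1.1 to the first and the case $p=\infty$ to the second.

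Without analyticity, Stein's condition is sharp.

**Theorem 1.4.** *(i) For every $B\in\mathcal B$, (1.3) holds for all $f\in L\log L$.*

*(ii) Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Phi(t)=o(t\log t)$ as $t\to\infty$. For every $B$ in a dense $G_\delta$ subset of $\mathcal B$, there is $f\in L^1(\mathbb T^n)$ such that*
$$f=0\ \text{near }0,\qquad\int_{\mathbb T^n}\Phi(|f|)<\infty,\qquad\limsup_{R\to\infty}|S_Rf(0)|=\infty.\tag{1.4}$$

The last result is a quantitative form of Bochner's counterexample. It limits any further improvement of Theorem 1.1.

**Theorem 1.5.** *Let $B$ be analytic, and let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Phi(t)=o(t\log\log t)$. Then some $f\in L^1(\mathbb T^n)$ satisfies (1.4).*

**Remark 1.6.** We do not determine the exact class for the ball: Theorems 1.1 and 1.5 leave a gap between $L\log\log L$ and $L(\log L)^{2/3}$. We shall see in Subsection 3.3 that localization in $L(\log L)^\beta$, $\beta>0$, forces $D_R(x)=O_x(\log^\beta R)$ at every $x\in\mathbb T^n\setminus\{0\}$. A smaller exponent would therefore require a pointwise bound stronger than the one we obtain from Vinogradov's method.

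### 1.4 Method and outline

Poisson summation reduces $D_R-H_R$ to a sum over dyadic $M$ of averages of $e(Rh(x+m))$, taken over lattice points $m$ of size $M$. We estimate these averages pointwise by the bilinear method of Vinogradov [15] and Korobov [7], which Walfisz [16] applied to arithmetic error terms. The method needs lower bounds for high derivatives of the phase. As in [9], we discard small neighbourhoods of their zeros, and analyticity controls the discarded set.

The resulting bound deteriorates as $R\to\infty$, whereas localization requires estimates that are uniform in $R$. To obtain them we linearize the phase in $x$ on very short segments and apply the classical majorant principle for even moments (see [10, Ch. 7]). This replaces the phase $Rh$ by $\xi\,\partial_1h$, where the size of $\xi$ can be chosen in terms of $M$ and $p$ alone. We then apply Vinogradov's method to the new phase.

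Section 2 collects the tools and states the two main lemmas. The theorems are deduced in Section 3, and the two lemmas are proved in Sections 4 and 5.

## 2. Preliminaries

For $u\in\mathbb S^{n-1}$, let $\kappa(u)$ be the Gaussian curvature of $\partial B$ at the point with outer normal $u$. Define
$$a(x):=\pi^{-\delta-1}\Gamma(\delta+1)\,|x|^{-n}h(u)^{-\delta}\kappa(u)^{-1/2},\qquad u=x/|x|.$$
This function is smooth, positive and homogeneous of degree $-n$. Since $1/\kappa(u)$ is the determinant of the Hessian of $h$ on $u^\perp$, the value $a(u)$ is a continuous function of the derivatives of $h$ of order at most two at $u$.

The first lemma is standard. For the ball it is the asymptotic formula for the Bessel function $J_{n-1/2}$.

**Lemma 2.1.** *For $B\in\mathcal B$, $R>0$ and $x\ne0$,*
$$H_R(x)=a(x)\cos\big(2\pi Rh(x)-\tfrac{n\pi}2\big)+O(R^{-1}|x|^{-n-1}).\tag{2.1}$$
*There is $N_0=N_0(n)\ge2$ such that the implied constant is uniform on a $C^{N_0}$ neighbourhood of $h$ in $\mathcal B$.*

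*Proof.* By scaling we may take $R=1$, and the case $|x|\le1$ is trivial. Split $b$ by a smooth cutoff in $\rho$. The part supported near the origin has integrable derivatives up to order $n+1$, so it contributes $O(|x|^{-n-1})$. The other part contributes
$$\int_0^1\chi(t)(1-t^2)^\delta t^{n-1}I(tx)\,dt,\qquad I(x):=\int_{\partial B}e(x\cdot\xi)\,\xi\cdot\nu(\xi)\,dS(\xi).$$
Here $\nu$ is the outer normal, and $\chi$ is smooth, equal to $0$ near $0$ and to $1$ near $1$. Stationary phase [13, Ch. VIII] gives
$$I(x)=2\operatorname{Re}\Big(e(h(x))\sum_{l=0}^nA_l(x)\Big)+O(|x|^{-n-1}),$$
where $A_l$ is homogeneous of degree $-\delta-l$ and $A_0(u)=e^{-i\pi\delta/2}h(u)\kappa(u)^{-1/2}$ on the sphere. For smooth $\eta$ vanishing near $0$, the endpoint expansion [3, §2.8] gives
$$\int_0^1(1-t)^\delta\eta(t)e^{i\lambda t}dt=\Gamma(\delta+1)\eta(1)e^{i\lambda-i\pi(\delta+1)/2}\lambda^{-\delta-1}+O(\lambda^{-\delta-2}).$$
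Applying this termwise with $\lambda=2\pi h(x)$ yields (2.1), because $2\delta+1=n$. The errors depend only on finitely many derivatives of $h$ and on positive lower bounds for $h$ and for its tangential Hessian on the sphere. This gives the uniformity. ∎

Fix a smooth, radial, radially nonincreasing function $\phi$ with $\phi(y)=1$ for $|y|\le1$ and $\phi(y)=0$ for $|y|\ge2$. Then $\psi(y):=\phi(y)-\phi(2y)$ is nonnegative and supported in $1/2\le|y|\le2$. For $x\in Q$ put
$$\theta_m(x):=2\pi Rh(x+m)-\frac{n\pi}2,\qquad\Sigma_j(x):=\sum_{m\in\mathbb Z^n\setminus\{0\}}\psi(2^{-j}m)\,a(x+m)\cos\theta_m(x).$$

**Lemma 2.2.** *Let $B\in\mathcal B$ and $R\ge10$, and define the integer $J$ by $R^{2n+2}\le2^J<2R^{2n+2}$. For $x\in Q$,*
$$D_R(x)-H_R(x)=\sum_{m\ne0}\phi(2^{-J}m)\,a(x+m)\cos\theta_m(x)+O(R^{-1})=\sum_{j=0}^J\Sigma_j(x)+O(R^{-1}),\tag{2.2}$$
*with the same uniformity as in Lemma 2.1.*

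*Proof.* Let $T:=2^J$. Poisson's formula gives
$$\sum_mH_R(x+m)\,\phi\Big(\frac{x+m}T\Big)=\sum_k\widetilde b(k)e(k\cdot x),\qquad\widetilde b:=b(\cdot/R)*T^n\widehat\phi(T\,\cdot).$$
Since $\delta\ge1/2$, the function $b(\cdot/R)$ is Hölder continuous of order $1/2$, uniformly in $R$. It is supported in a ball $|\xi|\le C_0R$. Also $\int\widehat\phi=1$. Hence $\widetilde b(k)-b(k/R)$ is $O(T^{-1/2})$ for $|k|\le2C_0R$, and $O((T|k|)^{-n-1})$ for the other $k$. The right side is therefore $D_R(x)+O(R^{-1})$.

On the left, the term $m=0$ is $H_R(x)$. In the other terms we insert (2.1), with total error $O(R^{-1})$. We then replace $\phi((x+m)/T)$ by $\phi(m/T)$, with total error $O(T^{-1})$. The second equality in (2.2) follows by telescoping. ∎

The counterexamples will be assembled by the next lemma. For a nondecreasing $\Phi\ge0$, put
$$\Psi(T):=1+\sup_{1\le t\le T}\frac{\Phi(t)}t,\qquad T\ge1.$$

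**Lemma 2.3.** *Let $g_1,g_2,\dots$ vanish on a fixed neighbourhood of $0$ in $\mathbb T^n$, with $\|g_j\|_1\le1$ and $\|g_j\|_\infty\le T_j$, where $T_j\ge1$. If $R_j\to\infty$ and $|S_{R_j}g_j(0)|/\Psi(T_j)\to\infty$, then some $f\in L^1$ satisfies (1.4).*

*Proof.* After passing to a subsequence, the ratio is at least $8^j$. Put $d_j:=4^{-j}/\Psi(T_j)$, and for $z\in\ell^\infty$ let $f_z:=\sum_jz_jd_jg_j\in L^1$. The bounded functional $z\mapsto S_{R_j}f_z(0)$ has norm at least $2^j$. By the uniform boundedness principle, there is $z$ with $\|z\|_\infty\le1$ such that $f:=f_z$ satisfies $\sup_j|S_{R_j}f(0)|=\infty$.

Since $\sum_j2^{-j}=1$, for almost every $x$ there is $j$ with $|f(x)|\le2^jd_j|g_j(x)|\le T_j$. If $|f(x)|\ge1$, this gives $\Phi(|f(x)|)\le2^{-j}|g_j(x)|$. Thus $\int\Phi(|f|)\le\Phi(1)+1$. ∎

We now state the main estimates. Fix a smooth function $w\ge0$ supported in $\{|y|\le2,\ |y'|\ge1/4\}$. For $g=h$ or $g=\partial_1h$, with the convention $\partial_1h(0):=0$, define
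$$E_g(M,F,x):=M^{-n}\sum_{m\in\mathbb Z^n}w\Big(\frac mM\Big)e\Big(Fg\Big(\frac{x+m}M\Big)\Big),$$
and put
$$U_{R,M}(x):=E_h(M,RM,x)=M^{-n}\sum_{m\in\mathbb Z^n}w\Big(\frac mM\Big)e(Rh(x+m)).$$
These sums are trivially $O(1)$ for $M\ge1$.

**Lemma 2.4.** *Let $B$ be analytic and $g\in\{h,\partial_1h\}$. If $M\ge2$ and $|F|=M^\tau$ with $\tau\ge1$, then*
$$\sup_{x\in2Q}|E_g(M,F,x)|\lesssim M^{-c/\tau^2},$$
*with constants independent of $\tau$.*

**Lemma 2.5.** *Let $R\ge10$ and $M\ge1$.*

*(i) For every $B\in\mathcal B$, we have $\|U_{R,M}\|_{L^2(Q)}\lesssim R^{-1/6}+M^{-1/2}$.*

*(ii) If $B$ is analytic and $2\le p<\infty$, then $\|U_{R,M}\|_{L^p(Q)}\lesssim M^{-cp^{-2/3}}$.*

## 3. Proof of main results

Every $y$ with $|y|\ge1/2$ has distance greater than $1/4$ from some coordinate axis. By a partition of unity, $\psi a=\sum_{i=1}^nw_i$, where $w_i\ge0$ is smooth and supported in $\{|y|\le2,\ \operatorname{dist}(y,\mathbb R\mathbf e_i)\ge1/4\}$. For $x\in Q$ and $m\ne0$ we have $a(x+m)=a(m)+O(|m|^{-n-1})$. The homogeneity of $a$ therefore gives
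$$|\Sigma_j(x)|\le\sum_{i=1}^n|U^{(i)}_{R,2^j}(x)|+O(2^{-j}),\tag{3.1}$$
where $U^{(i)}$ is formed with the weight $w_i$. After a permutation of the coordinates, Lemmas 2.4 and 2.5 apply to each $U^{(i)}$.

We shall also use the following form of the Riemann–Lebesgue lemma. If $\varphi$ is a real $C^1$ function on an open set, $\nabla\varphi\ne0$ almost everywhere, and $u$ is integrable on that set, then
$$\int u(x)\,e(R\varphi(x))\,dx\to0\qquad(R\to\infty).\tag{3.2}$$
Indeed, the image of the measure $u\,dx$ under $\varphi$ is absolutely continuous.

### 3.1 Proof of Theorem 1.2

For $2\le p<\infty$, (2.2), (3.1) and Lemma 2.5(ii) give
$$\|D_R-H_R\|_{L^p(Q)}\lesssim\sum_{j\ge0}2^{-cjp^{-2/3}}\lesssim p^{2/3}.$$
For $1\le j\le J$ we have $\log(2^jR)\lesssim\log R$. Lemma 2.4 with $M=2^j$ and $F=2^jR$ thus yields
$$\|D_R-H_R\|_{L^\infty(Q)}\lesssim\sum_{j\ge0}\exp\Big(-\frac{cj^3}{(\log R)^2}\Big)\lesssim(\log R)^{2/3}.$$
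Since $|Q|=1$, the theorem follows. ∎

### 3.2 Proof of Theorems 1.1 and 1.4(i)

First let $B\in\mathcal B$ be arbitrary. As $2^J\le R^{2n+3}$, (3.1) and Lemma 2.5(i) give
$$\|\Sigma_j\|_{L^2(Q)}\lesssim2^{-cj},\qquad\|\Sigma_j\|_{L^\infty(Q)}\lesssim1\qquad(0\le j\le J).\tag{3.3}$$
Hence $\|\Sigma_j\|_p\lesssim2^{-2cj/p}$, and summation gives $\|D_R-H_R\|_{L^p(Q)}\lesssim p$ for $p\ge2$.

Let $\beta=2/3$ in the setting of Theorem 1.1 and $\beta=1$ in that of Theorem 1.4(i). Constants may now depend on $r$. Define $K_R:=D_R-H_R\mathbf 1_{\{|y|<r\}}$ on $Q$ and extend it periodically. We must show that $\|f*K_R\|_\infty\to0$.

By (2.1), $H_R=O(1)$ for $|y|\ge r$. Thus $\|K_R\|_p\lesssim p^\beta$ for all $p\ge1$ and $R\ge10$. Expanding the exponential in its power series, we find a constant $C_1$ such that
$$\int_Q\exp\big((|K_R|/C_1)^{1/\beta}\big)\le2.\tag{3.4}$$

Next, $\widehat{K_R}(k)\to0$ for each $k$. To see this, write $\mathbf 1_{\{|y|<r\}}e(-k\cdot y)=u+v$, where $u\in C_c^\infty$, $u(0)=1$, and $v$ is bounded, compactly supported and zero near $0$. Then $\int H_Ru\to1$ by Fourier inversion, and $\int H_Rv\to0$ by (2.1) and (3.2). Also $\widehat{D_R}(k)=b(k/R)\to1$, which proves the claim.

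Since $K_R$ is bounded in $L^2$, the Cauchy–Schwarz inequality on the tails of the series now gives
$$\|g*K_R\|_\infty\le\sum_k|\widehat g(k)|\,|\widehat{K_R}(k)|\to0\qquad\text{for every }g\in L^2.\tag{3.5}$$

For $s,t\ge0$ one has $st\lesssim s\log^\beta(2+s)+\exp(t^{1/\beta})$, as is seen by comparing $t^{1/\beta}$ with $2\log(2+s)$. Given $f\in L(\log L)^\beta$ and $\lambda\ge1$, choose $T$ so large that $f_T:=f\mathbf 1_{\{|f|>T\}}$ satisfies
$$\int\lambda|f_T|\log^\beta(2+\lambda|f_T|)\le1.$$
Then (3.4) gives $\|f_T*K_R\|_\infty\lesssim1/\lambda$, while (3.5) applies to $f-f_T$. Hence $\limsup_R\|f*K_R\|_\infty\lesssim1/\lambda$. Letting $\lambda\to\infty$ proves (1.3). ∎

### 3.3 Proof of Theorem 1.4(ii)

Let $x_0:=\mathbf e_1/2$.

*Step 1: making $D_R(x_0)$ large.* Fix $B\in\mathcal B$ and $N\ge N_0$. We claim that for every sufficiently large $R$ there is a body in $\mathcal B$, with support function $\widetilde h$ and kernel $\widetilde D_R$, such that
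$$\|\widetilde h-h\|_{C^N(\mathbb S^{n-1})}\lesssim_NR^{-1/2},\qquad|\widetilde D_R(x_0)|\gtrsim_N\log R.\tag{3.6}$$

The points $x_0+m$ are the vectors $v/2$ with $v\in\mathcal V:=(2\mathbb Z+1)\times(2\mathbb Z)^{n-1}$. By (2.1) and (2.2),
$$D_R(x_0)=2^n\sum_{v\in\mathcal V}\phi_v\,a(v)\cos\big(\pi Rh(v)-\tfrac{n\pi}2\big)+O(1).\tag{3.7}$$
Here the numbers $\phi_v\in[0,1]$ do not depend on the body, equal $1$ for $|v|\le R$, and vanish for $|v|>2^{J+3}$. The formula holds uniformly on a $C^{N_0}$ neighbourhood of $h$.

Put $Z:=R^{1/(2N(n+2))}$ and $\varrho:=Z^{-n-2}$. Let $\mathcal P$ be the set of primitive vectors $v\in\mathcal V$ with $|v|\le Z$. Each element of $\mathcal V$ is a positive odd multiple of a primitive element of $\mathcal V$, so
$$\sum_{v\in\mathcal P}|v|^{-n}\ge\frac1{\zeta(n)}\sum_{v\in\mathcal V,\ |v|\le Z}|v|^{-n}\gtrsim\log Z.\tag{3.8}$$
Nonparallel integer vectors $v,\widetilde v$ satisfy $|v\wedge\widetilde v|\ge1$, whence
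$$\Big|\frac v{|v|}-\frac{\widetilde v}{|\widetilde v|}\Big|\ge\frac1{|v||\widetilde v|}.\tag{3.9}$$
For large $R$, the cones $\Gamma_v:=\{x\ne0:|x/|x|-v/|v||<\varrho\}$, $v\in\mathcal P$, are therefore disjoint.

Take a smooth radial function $\chi$, supported in the open unit ball, with $\chi(0)=1$. Set
$$h_\pm(x):=h(x)+\frac{|x|}R\sum_{v\in\mathcal P}t_v^\pm\,\chi\Big(\frac{x/|x|-v/|v|}\varrho\Big),$$
where $t_v^\pm=t_{-v}^\pm\in[0,2]$ are chosen so that $\cos(\pi Rh_\pm(v)-n\pi/2)=\pm1$. The functions $h_\pm$ are even, and
$$\|h_\pm-h\|_{C^N(\mathbb S^{n-1})}\lesssim_NR^{-1}\varrho^{-N}=R^{-1/2}.$$
For large $R$ they are thus support functions of bodies in $\mathcal B$. Their amplitudes $a_\pm$ equal $(1+o(1))a$ uniformly, and they coincide with $a$ outside the cones.

Subtract the formulas (3.7) for these two bodies. Only vectors in the cones contribute. The vectors of $\mathcal V$ on the ray through $v\in\mathcal P$ are $v,3v,5v,\dots$, and they contribute at least
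$$2^n\big(a_+(v)+a_-(v)\big)\Big(1-\sum_{l\ge3,\ l\text{ odd}}l^{-n}\Big)\gtrsim|v|^{-n}.$$
By (3.9), every integer vector $\widetilde v\in\Gamma_v$ off this ray has $|\widetilde v|\ge(Z\varrho)^{-1}$. The cone contains $O(Y(1+\varrho Y)^{n-1})$ integer vectors with $Y\le|\widetilde v|<2Y$. For $Y\ge(Z\varrho)^{-1}$, their contribution is $O((Y^{-1}+\varrho)^{n-1})=O(Z\varrho)$.

There are $O(Z^n)$ cones and $O(\log R)$ relevant dyadic values of $Y$. So the vectors off the rays contribute $O(Z^{-1}\log R)=o(1)$ in total. By (3.8), the two kernels differ at $x_0$ by at least $c\log Z-O(1)$. One of them therefore satisfies (3.6).

*Step 2: a category argument.* The function $\omega(R):=\Psi(R^{n(n+1)})$ is $o(\log R)$. For integers $l\ge10$ let
$$\mathcal G_l:=\{B\in\mathcal B:\ |D_R(x_0)|>l\,\omega(R)\ \text{for some }R\ge l\}.$$
For fixed $R$, the value $D_R(x_0)$ depends continuously on $B$, so $\mathcal G_l$ is open. It is dense by (3.6), since every neighbourhood of $h$ contains a $C^N$ ball for some $N$. Thus $\bigcap_l\mathcal G_l$ is a dense $G_\delta$ set.

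Fix $B$ in this set. Let $g_R$ be the indicator function of the cube with centre $x_0$ and side $R^{-n-1}$, normalized to have integral $1$. Then $\|g_R\|_\infty=R^{n(n+1)}$. Since $D_R$ is even and $|\nabla D_R|\lesssim R^{n+1}$,
$$S_Rg_R(0)=D_R(x_0)+O(1).$$
Hence $|S_Rg_R(0)|/\omega(R)\to\infty$ along a sequence of radii tending to infinity, and Lemma 2.3 completes the proof. ∎

The last paragraph applies to any body and any nonzero point of $\mathbb T^n$ at which $|D_R|/\omega(R)$ is unbounded. Taking $\Phi(t)=t\log^\beta(2+t)$ gives the assertion in Remark 1.6.

### 3.4 Proof of Theorem 1.5

As in Bochner's argument (see [14, Ch. VII]), we use the independence of the phases. Let $(c_m)$ be a finitely supported nonzero family of integers, and put $\varphi(x):=\sum_mc_mh(x+m)$. This function is continuous on $\mathbb R^n$ and analytic on the connected set $\mathbb R^n\setminus\mathbb Z^n$. It is not constant, because it is not differentiable at $-m$ when $c_m\ne0$. Hence $\nabla\varphi\ne0$ almost everywhere, and (3.2) applies to it.

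Fix a closed ball $V\subset\operatorname{int}Q\setminus\{0\}$. For a fixed $M\ge2$, consider the Riesz product
$$g_R(x):=\frac{\mathbf 1_V(x)}{2|V|}\prod_{|m|\le M}\big(1+\cos\theta_m(x)\big).$$
It satisfies $0\le g_R\le T_M:=\exp(CM^n)$. Expanding the product and using (3.2), we obtain $\|g_R\|_1\to1/2$ and
$$\int g_R(x)\,a(x+m)\cos\theta_m(x)\,dx\to\begin{cases}\dfrac1{4|V|}\displaystyle\int_Va(x+m)\,dx,&|m|\le M,\\[2mm]0,&|m|>M.\end{cases}$$

Fix $i$ with $2^i\ge M$. By (2.1), (2.2) and (3.3), for large $R$,
$$\Big\|D_R-\sum_m\phi(2^{-i}m)\,a(\cdot+m)\cos\theta_m\Big\|_{L^2(V)}\lesssim2^{-ci}+R^{-1}.$$
Integrate against $g_R$, let $R\to\infty$, and then let $i\to\infty$. This gives
$$\lim_{R\to\infty}S_Rg_R(0)=\frac1{4|V|}\sum_{|m|\le M}\int_Va(x+m)\,dx\gtrsim\log M.$$
On the other hand, $\Psi(T_M)=o(\log\log T_M)=o(\log M)$. Choosing a sufficiently large $R$ for each integer $M$, we conclude by Lemma 2.3. ∎

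## 4. Proof of Lemma 2.4

Throughout this section $B$ is analytic.

### 4.1 Derivatives of the phase

**Lemma 4.1.** *There is a constant $C$ with the following properties.*

*(i) For $l\ge1$ and $1/5\le|y|\le5$, we have $|\partial_1^lh(y)|\le C^l\,l!$.*

*(ii) Let $l\ge2$, $0<\varepsilon\le1/2$ and $1/5\le|y'|\le3$. Then*
$$|\partial_1^lh(y_1,y')|\ge\varepsilon^{Cl\log l}$$
*for all $y_1\in[-3,3]$ outside at most $Cl\log l$ intervals, each of length at most $C\varepsilon$.*

*Proof.* The function $h$ extends holomorphically to a complex neighbourhood of the annulus in (i), so Cauchy's estimates give (i).

For (ii), put $u':=y'/|y'|$ and $G(\theta):=(\partial_1^lh)(\sin\theta,u'\cos\theta)$. By the same estimates, $G$ is $2\pi$-periodic and holomorphic in a strip $|\operatorname{Im}\theta|<\sigma$, where $|G|\le C^l\,l!$. The constants $\sigma$ and $C$ do not depend on $l$ or $u'$.

We first show that $G$ is not small everywhere. The function $q(t):=\partial_1h(t,u')$ satisfies $\|q\|_{L^\infty(\mathbb R)}\lesssim1$, and $q'(0)\gtrsim1$ by curvature. By homogeneity,
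$$|q^{(l-1)}(t)|=(1+t^2)^{(1-l)/2}|G(\arctan t)|\le\max_{\mathbb R}|G|.$$
Kolmogorov's inequality [6] states that $\|q'\|_\infty\le2\|q\|_\infty^{1-1/d}\|q^{(d)}\|_\infty^{1/d}$ on $\mathbb R$, for every integer $d\ge1$. With $d=l-1$ it gives a real $\theta_0$ such that $|G(\theta_0)|\ge c^l$.

The map $z=\tanh(\pi(\theta-\theta_0)/(4\sigma))$ takes the strip conformally onto the unit disc. It maps $[\theta_0-\pi,\theta_0+\pi]$ onto a fixed interval $[-r_0,r_0]$, $r_0<1$, and is bi-Lipschitz there. In the variable $z$, the function $G/(C^l\,l!)$ becomes a holomorphic function $G_1$ with
$$|G_1|\le1,\qquad|G_1(0)|\ge e^{-L},\qquad1\le L\lesssim l\log l.$$

Let $r_1:=(1+r_0)/2$. By Jensen's formula, $G_1$ has $O(L)$ zeros $z_i$ in $|z|\le r_1$, counted with multiplicity. Divide $G_1$ by the corresponding Blaschke factors. The quotient $G_2$ has no zeros in $|z|\le r_1$, and it satisfies $|G_2|\le1$ and $|G_2(0)|\ge e^{-L}$. Harnack's inequality for $-\log|G_2|$ gives $|G_2|\ge e^{-CL}$ on $|z|\le r_0$.

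Each Blaschke factor has modulus at least $|z-z_i|/2$. Hence $|G_1(z)|\ge\varepsilon^{CL}$, with a larger $C$, whenever $z\in[-r_0,r_0]$ has distance at least $\varepsilon$ from all the $z_i$. Finally,
$$\partial_1^lh(y)=|y|^{1-l}G\big(\arctan(y_1/|y'|)\big),$$
and $y_1\mapsto\arctan(y_1/|y'|)$ is uniformly bi-Lipschitz on $[-3,3]$. Together with the periodicity of $G$, this proves (ii). ∎

### 4.2 A bilinear estimate

Let $J_{s,k}(P)$ be the number of solutions of
$$v_1^r+\dots+v_s^r=v_{s+1}^r+\dots+v_{2s}^r\qquad(1\le r\le k)$$
in integers $1\le v_i\le P$. Vinogradov's mean value theorem, in the form given in [4, Ch. VI], states that for integers $k\ge2$, $\ell\ge1$, $s\ge k\ell$ and $P\ge1$,
$$J_{s,k}(P)\le(k\ell)^{6k\ell}(2k)^{4k(k+1)\ell}\,P^{\,2s-\frac{k(k+1)}2\left(1-(1-1/k)^\ell\right)}.$$
We only use the following consequence, obtained with $\ell=12k$ and $s=12k^2$:
$$J_{s,k}(P)\le e^{Ck^4}P^{\,2s-k(k+1)/2+10^{-5}k^2}.\tag{4.1}$$

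The next lemma is the Vinogradov–Korobov argument with the parameters that we need.

**Lemma 4.2.** *Let $M\ge2$, $\tau\ge1$, $k:=\lceil12\tau\rceil$ and $P:=\lceil M^{2/5}\rceil$. Let $\alpha_1,\dots,\alpha_k$ be real numbers such that*
$$M^{-7r/10}\le|\alpha_r|\le M^{-r/3}\qquad\text{whenever }2\tau\le r\le3\tau.\tag{4.2}$$
*Then, with absolute constants,*
$$W:=\sum_{u,v=1}^Pe\Big(\sum_{r=1}^k\alpha_ru^rv^r\Big)=O\big(P^2M^{-c/\tau^2}\big).$$

*Proof.* Let $s:=12k^2$ and $Y_r:=sP^r$. For $\lambda\in\mathbb Z^k$, let $\mathcal N(\lambda)$ count the tuples in $\{1,\dots,P\}^{2s}$ with
$$v_1^r+\dots+v_s^r-v_{s+1}^r-\dots-v_{2s}^r=\lambda_r\qquad(1\le r\le k).$$
Then $\mathcal N$ is supported in the box $|\lambda_r|\le Y_r$, its sum is $P^{2s}$, and $\mathcal N(\lambda)\le J_{s,k}(P)$ by orthogonality. Hölder's inequality in $u$ gives
$$|W|^{2s}\le P^{2s-1}\sum_\lambda\mathcal N(\lambda)\Big|\sum_{u=1}^Pe\Big(\sum_r\alpha_r\lambda_ru^r\Big)\Big|.$$
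Apply Hölder's inequality in $\lambda$ with the weight $\mathcal N$, bound the remaining factor $\mathcal N(\lambda)$ by $J_{s,k}(P)$ on the box, and expand the $2s$-th power of the inner sum. We obtain
$$|W|^{4s^2}\le P^{8s^2-4s}J_{s,k}(P)^2\prod_{r=1}^kV_r,\qquad V_r:=\sum_{|\mu|\le Y_r}\Big|\sum_{|\lambda|\le Y_r}e(\alpha_r\lambda\mu)\Big|.\tag{4.3}$$

We always have $V_r\le9Y_r^2$. Suppose now that $2\tau\le r\le3\tau$, and put $\vartheta:=M^{-r/3}$. The number of integers $|\mu|\le Y_r$ for which $\alpha_r\mu$ is within $\vartheta$ of an integer is at most $(2|\alpha_r|Y_r+3)(2\vartheta/|\alpha_r|+1)$. For the other $\mu$, the inner sum is at most $1/(2\vartheta)$ in modulus. Using (4.2) and $Y_r\ge M^{2r/5}$, we get
$$\frac{V_r}{Y_r^2}\lesssim\vartheta+|\alpha_r|+\frac\vartheta{|\alpha_r|Y_r}+\frac1{\vartheta Y_r}\lesssim M^{-r/30}.$$

The interval $[2\tau,3\tau]$ contains at least $\tau/2$ integers, and their sum is at least $\tau^2$. Also $\prod_rY_r^2=s^{2k}P^{k(k+1)}$. Since $P\le M$ and $k\le13\tau$, (4.1) and (4.3) give
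$$\big(|W|/P^2\big)^{4s^2}\le e^{Ck^4}P^{2\cdot10^{-5}k^2}M^{-\tau^2/30}\le e^{Ck^4}M^{-\tau^2/60}.$$
As $4s^2=576k^4\lesssim\tau^4$, taking roots proves the lemma. ∎

### 4.3 Completion of the proof

By conjugation we may take $F=M^\tau>0$. We may also assume that $M$ exceeds a large constant and that $\tau^2\le\log M$, since otherwise the trivial bound suffices. Let $k$ and $P$ be as in Lemma 4.2, so that $k\le13\sqrt{\log M}$ and $P^2\le4M^{4/5}$.

Put $y_m:=(x+m)/M$. If $w(m/M)\ne0$, then
$$y_m\in\Omega:=\{y:\ |y|\le3,\ |y'|\ge1/5\}.\tag{4.4}$$
For $1\le u,v\le P$, replace $m$ by $m+uv\,\mathbf e_1$ in the sum defining $E_g$. This changes the weight by $O(M^{-1/5})$. Averaging over $u$ and $v$ gives
$$|E_g(M,F,x)|\lesssim M^{-1/5}+M^{-n}\sum_mw\Big(\frac mM\Big)\,P^{-2}\Big|\sum_{u,v=1}^Pe\Big(Fg\Big(y_m+\frac{uv}M\mathbf e_1\Big)\Big)\Big|.\tag{4.5}$$

By Lemma 4.1(i), there is a constant $C_1$ such that $|\partial_1^rg|/r!\le C_1^r$ for all $r\ge1$ on the segments occurring here. Taylor's formula gives
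$$Fg\Big(y_m+\frac{uv}M\mathbf e_1\Big)=Fg(y_m)+\sum_{r=1}^k\alpha_r(m)u^rv^r+O(M^{-1}),\qquad\alpha_r(m):=M^{\tau-r}\,\frac{\partial_1^rg(y_m)}{r!}.$$
Indeed, the remainder is at most $M^\tau(4C_1M^{-1/5})^{k+1}\le M^{\tau-(k+1)/6}\le M^{-1}$.

Call $m$ *good* if $|\partial_1^rg(y_m)|/r!\ge M^{-r/30}$ for all $2\le r\le k$. For good $m$ and $2\tau\le r\le3\tau$,
$$M^{-7r/10}=M^{r/3-r-r/30}\le|\alpha_r(m)|\le C_1^rM^{-r/2}\le M^{-r/3}.$$
By Lemma 4.2, the good points contribute $O(M^{-c/\tau^2})$ to (4.5).

It remains to count the other points. Fix $m'$, and apply Lemma 4.1(ii) for all $2\le l\le k+1$. Since $r!\le k^r$, there is a constant $C_2\ge1$ such that
$$\frac{|\partial_1^rg(y_m)|}{r!}\ge\varepsilon^{C_2r\log k}\qquad(2\le r\le k),$$
except for $O(k^3(\varepsilon M+1))$ values of $m_1$. Choose $\varepsilon:=M^{-1/(30C_2\log k)}$, so that the right side equals $M^{-r/30}$.

Because $k\le13\sqrt{\log M}$ and $M$ is large, we have $M^{-1}\le\varepsilon\le1/2$ and $k^3\le\varepsilon^{-1/2}$. The points that are not good therefore contribute $O(\varepsilon^{1/2})$ to (4.5). Since $\log k\lesssim\tau^2$, this is $O(M^{-c/\tau^2})$. Lemma 2.4 is proved. ∎

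## 5. Proof of Lemma 2.5

We may assume that $M$ is large, so that (4.4) holds for all $x\in2Q$.

### 5.1 Reduction to a smaller frequency

For $\Xi\ge1$, let $\Lambda(\xi):=\Xi^{-1}(1-|\xi|/\Xi)_+$. This is a probability density on $\mathbb R$, and
$$\widehat\Lambda(t)=\Big(\frac{\sin\pi\Xi t}{\pi\Xi t}\Big)^2\ge0.$$

**Lemma 5.1.** *Let $B\in\mathcal B$, let $p\ge2$ be an even integer, and let $1\le\Xi\le R/2$. Then*
$$\|U_{R,M}\|_{L^p(Q)}\lesssim\frac{\Xi^2}R+\sup_{x\in2Q}\Big(\int_{\mathbb R}|E_{\partial_1h}(M,\xi,x)|^p\,\Lambda(\xi)\,d\xi\Big)^{1/p},$$
*with a constant independent of $p$ and $\Xi$.*

*Proof.* For $|\xi|\le\Xi$ we have $Q\subset2Q+(\xi/R)\mathbf e_1$. Hence
$$\|U_{R,M}\|_{L^p(Q)}^p\le\int_{2Q}\int_{\mathbb R}\Big|U_{R,M}\Big(x+\frac\xi R\mathbf e_1\Big)\Big|^p\Lambda(\xi)\,d\xi\,dx.\tag{5.1}$$
Fix $x\in2Q$. Put $c_m:=M^{-n}w(m/M)\ge0$ and $t_m:=\partial_1h(x+m)=\partial_1h(y_m)$. Since $\partial_1^2h$ is bounded outside the unit ball, Taylor's formula gives
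$$U_{R,M}\Big(x+\frac\xi R\mathbf e_1\Big)=\sum_mc_m\,e(Rh(x+m))\,e(\xi t_m)+O\Big(\frac{\Xi^2}R\Big).\tag{5.2}$$

Write $p=2q$ and expand the $p$-th power of the main term. Because $c_m\ge0$ and $\widehat\Lambda\ge0$, removing the unimodular factors $e(Rh(x+m))$ can only increase the integral:
$$\begin{aligned}\int\Big|\sum_mc_m\,e(Rh(x+m))\,e(\xi t_m)\Big|^{2q}\Lambda(\xi)\,d\xi&\le\sum_{m^{(1)},\dots,m^{(2q)}}\Big(\prod_{i=1}^{2q}c_{m^{(i)}}\Big)\,\widehat\Lambda\Big(\sum_{i\le q}t_{m^{(i)}}-\sum_{i>q}t_{m^{(i)}}\Big)\\&=\int|E_{\partial_1h}(M,\xi,x)|^{2q}\,\Lambda(\xi)\,d\xi.\end{aligned}$$
The lemma follows from (5.1), (5.2) and Minkowski's inequality, since $|2Q|^{1/p}\le2^n$. ∎

### 5.2 Proof of (i)

Take $p=2$ and $\Xi=R^{1/3}$. By curvature, $\partial_1^2h\gtrsim1$ on $\Omega$. Each line parallel to $\mathbf e_1$ meets $\Omega$ in a segment, if at all. Hence, for fixed $m'$, the numbers $t_m$ with $c_m\ne0$ are separated by at least $c/M$. For any real $t$, the sum of $\widehat\Lambda(t_m-t)$ over these points is therefore $O(1+M/\Xi)$. It follows that
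$$\int|E_{\partial_1h}(M,\xi,x)|^2\Lambda(\xi)\,d\xi=\sum_{m,\widetilde m}c_mc_{\widetilde m}\,\widehat\Lambda(t_m-t_{\widetilde m})\lesssim\frac1M+\frac1\Xi.$$
Lemma 5.1 now gives (i). ∎

### 5.3 Proof of (ii)

Since $|Q|=1$ and $[p,2p]$ contains an even integer, we may assume that $p$ is even. Put
$$\Xi:=M^{2p^{1/3}}.$$

*Case 1: $R\le\Xi^3$.* Then $M\le RM\le\Xi^4$. Lemma 2.4 applies with $g=h$ and $\tau\le8p^{1/3}$. It gives $|U_{R,M}(x)|\lesssim M^{-cp^{-2/3}}$ for every $x\in Q$.

*Case 2: $R>\Xi^3$.* Then Lemma 5.1 applies, and $\Xi^2/R\le M^{-1}$. For $M\le|\xi|\le\Xi$, Lemma 2.4 with $g=\partial_1h$ and $\tau\le2p^{1/3}$ gives
$$|E_{\partial_1h}(M,\xi,x)|\lesssim M^{-cp^{-2/3}}.$$
For $|\xi|<M$ we use the trivial bound, together with
$$\int_{|\xi|<M}\Lambda(\xi)\,d\xi\le\frac{2M}\Xi\le2M^{-p^{1/3}}.$$
Consequently,
$$\|U_{R,M}\|_{L^p(Q)}\lesssim M^{-1}+M^{-cp^{-2/3}}+\big(2M^{-p^{1/3}}\big)^{1/p}\lesssim M^{-cp^{-2/3}}.$$
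This completes the proof of Lemma 2.5. ∎

## References

[1] Sh. A. Alimov, V. A. Il'in and E. M. Nikishin, Convergence problems of multiple trigonometric series and spectral decompositions. I, *Russian Math. Surveys* 31:6 (1976), 29–86.

[2] S. Bochner, Summation of multiple Fourier series by spherical means, *Trans. Amer. Math. Soc.* 40 (1936), 175–207.

[3] A. Erdélyi, *Asymptotic Expansions*, Dover, 1956.

[4] A. A. Karatsuba, *Basic Analytic Number Theory*, Springer, 1993.

[5] J. Kim and A. Seeger, Riesz means of Fourier series and integrals: strong summability at the critical index, *Trans. Amer. Math. Soc.* 372 (2019), 2959–2999.

[6] A. N. Kolmogorov, On inequalities between the upper bounds of the successive derivatives of an arbitrary function on an infinite interval, *Amer. Math. Soc. Transl.* (1) 2 (1962), 233–243.

[7] N. M. Korobov, Estimates of trigonometric sums and their applications, *Uspekhi Mat. Nauk* 13:4 (1958), 185–192.

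[8] E. R. Liflyand, On the Bochner–Riesz means of critical order, *Proc. Amer. Math. Soc.* 125 (1997), 1443–1450.

[9] K. Matomäki, M. Radziwiłł, X. Shao, T. Tao and J. Teräväinen, Singmaster's conjecture in the interior of Pascal's triangle, *Q. J. Math.* 73 (2022), 1137–1177.

[10] H. L. Montgomery, *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis*, CBMS Regional Conference Series 84, Amer. Math. Soc., 1994.

[11] E. M. Stein, Localization and summability of multiple Fourier series, *Acta Math.* 100 (1958), 93–147.

[12] E. M. Stein, On certain exponential sums arising in multiple Fourier series, *Ann. of Math.* 73 (1961), 87–109.

[13] E. M. Stein, *Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals*, Princeton University Press, 1993.

[14] E. M. Stein and G. Weiss, *Introduction to Fourier Analysis on Euclidean Spaces*, Princeton University Press, 1971.

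[15] I. M. Vinogradov, A new estimate of the function $\zeta(1+it)$, *Izv. Akad. Nauk SSSR Ser. Mat.* 22 (1958), 161–164.

[16] A. Walfisz, *Weylsche Exponentialsummen in der neueren Zahlentheorie*, VEB Deutscher Verlag der Wissenschaften, 1963.
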